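\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Nm}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Pic}{Pic}

\title{Abundance of ordinary primes for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

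\begin{abstract}
We prove that every Hilbert newform of cohomological weight, over any totally real field, is ordinary at a set of primes of positive lower density, each prime being taken with a suitable place of the Hecke field. It follows that the ordinariness conjecture attributed to Serre holds, with positive lower density, for every cohomology group of rank two of a smooth projective variety over a totally real field.

The proof gives a lower bound, of the optimal order, for the height of a partial primitive of the form. Its main tool is a family of Hankel determinants of theta series, whose weights are far from parallel and whose heights are small.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $F$. By Mazur's theorem \cite{Ma73}, at almost every prime $\fp$ the Newton polygon of Frobenius on $H^i(X)$ lies on or above the Hodge polygon. The prime is \emph{ordinary} in degree $i$ if the polygons are equal.

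\begin{conjecture}[Ordinariness Conjecture]\label{conj}
For every $X$ and $i$, infinitely many primes are ordinary in degree $i$.
\end{conjecture}

Following Suh \cite{Su20}, we call a set of primes \emph{abundant} if its lower natural density is positive. The ordinary primes are expected to be abundant. This is known for abelian surfaces \cite{Og82,Sa16} and for various abelian varieties with small monodromy or extra endomorphisms \cite{Pi98,Su20,Fi20,WZ25}. For modular forms of parallel weight $2$ or $3$, Gee \cite[Lemma 3.2]{Ge09} over $\Q$, and Suh over totally real fields, find an abundant set of primes that are ordinary for at least one place of the Hecke field.

Away from the CM case these arguments rest on the Weil bound: a Frobenius trace divisible by $p$ has few possible values, and these can be excluded $\ell$-adically. This fails from weight $4$ on. Calegari, Dimitrov and Tang \cite[\S 15.5]{CDT24} related the question for Ramanujan's $\Delta$ to the denominators of its Eichler integral. Very recently Wang, Yi and Zhang \cite{WYZ26} proved that the ordinary primes of $\Delta$ have lower density greater than $1/500$.

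In this article we treat all weights, all levels and all totally real fields. For an embedding $\tau:F\to\R$, we say that a prime $\fp$ of degree one is \emph{$\tau$-ordinary} for a newform if the Newton and Hodge polygons agree at some place above $\tau(\fp)$ (Definition \ref{def-ord}). In parallel weight this means that the eigenvalue $a(\fp)$ is a unit at that place. The following collects Theorem \ref{thm-main} and Corollaries \ref{cor-split} and \ref{cor-rank2}.

\begin{theorem*}
Let $F$ be a totally real field, and let $\mathbf f$ be a cuspidal Hilbert newform over $F$ whose weights $k_\sigma\ge1$ have the same parity.
\begin{enumerate}
\item[(a)] If $k_\tau\ge2$, then the $\tau$-ordinary primes of $\mathbf f$ are abundant.
\item[(b)] If all $k_\sigma\ge2$, then (a) remains true when the residue characteristic is required to split completely in any given totally real field.
\item[(c)] If $X/F$ is smooth and projective and $b_i(X)=2$, then the primes that are ordinary in degree $i$ are abundant. In particular Conjecture \ref{conj} holds for $H^i(X)$.
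\end{enumerate}
\end{theorem*}

For a form of parallel weight with rational eigenvalues there is no place to choose, and (a) is the full ordinariness conjecture for its rank two Galois representation. For a larger Hecke field we do not prove ordinariness at all places above $p$ at once, which is the notion in \cite{Su20}. Thus the cases of parallel weight $2$ left open in \cite{Su20,WZ25} remain open. We do not compute the lower bound for the density.

From \cite{CDT24,WYZ26} we take the idea of detecting ordinary primes in the denominators of a primitive. From \cite{WYZ26} we also take the idea of playing these denominators against the $2$-adic divisibility of a determinant. Over a field of degree $d>1$ a new difficulty arises. The coefficients $a_\nu/\tau(\nu)$ with $\Tr\nu<\omega$ involve primes of norm up to about $\omega^d$, so abundance requires a lower bound of order $\omega^d$ for their height. A determinant built from forms of parallel weight gains only an amount of order $\omega$ in each row.

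We therefore use forms of weight $(w,w',\dots,w')$ with $w/w'$ of order $\omega^d$. The evident forms of such weights, theta series and Rankin--Cohen brackets, are too large by a logarithmic factor in the height. Hankel determinants of theta series are not: their coefficients are sums of squares of Vandermonde determinants, whose size is cancelled by their divisibility. Our determinant involves exponents far beyond $\omega$. We replace the tail of the primitive by a new variable, so that no further denominators enter.

\medskip
\noindent\textbf{Plan.} Section 2 bounds the height of the primitive from above in terms of ordinary primes. Section 3 prepares three tools: the forms of small height (\S\ref{sec-hankel}), a zero estimate (\S\ref{sec-zero}), and a $2$-adic expansion of the primitive in which only one weight grows (\S\ref{sec-2adic}). Section 4 combines them in an interpolation determinant, in the sense of Laurent \cite{Lau94}. Section 5 gives the applications.

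\section{Formulation}

\subsection{Ordinary primes}

Let $F$ be totally real of degree $d$. For $\nu\in F$ and $z=(z_\sigma)$ in the product $\mathfrak H^d$ of upper half planes, put $q^\nu=\exp(2\pi i\sum_\sigma\sigma(\nu)z_\sigma)$. We use the following facts about Hilbert modular forms on congruence subgroups \cite[\S1]{Sh78}, \cite[\S 6]{Ra78}. They are spanned by forms with algebraic Fourier coefficients. The coefficients of such a form lie in a number field and have bounded denominators. Applying an automorphism of $\C$ to the coefficients gives another modular form, with permuted weights.

Let $\mathbf f$ be a normalised cuspidal newform of level $\mathfrak n$, finite order character $\chi$, and weights $k_\sigma\ge1$ of the same parity. Put $k_0=\max k_\sigma$ and $m_\sigma=(k_0-k_\sigma)/2$. We normalise the eigenvalues $a(\fa)$ as in \cite[\S2]{Sh78}. They are multiplicative, and the Hecke polynomial at $\fp\nmid\mathfrak n$ is
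\[
x^2-a(\fp)x+\chi(\fp)\,\Nm\fp^{k_0-1}.
\]
For each fractional ideal $\mathfrak t$, the series
\[
f_{\mathfrak t}=\sum_{0\ll\nu\in\mathfrak t}a(\nu\mathfrak t^{-1})\prod_\sigma\sigma(\nu)^{-m_\sigma}\,q^\nu
\]
is a cusp form of weight $k$ on a congruence subgroup.

Let $L\subset\C$ be a finite Galois extension of $\Q$ containing the eigenvalues and the images of $F$. Define fractional ideals of $L$ by
\[
\mathfrak c(\fa)=a(\fa)\prod_\sigma\sigma(\fa)^{-m_\sigma}\cO_L .
\]
They are multiplicative in $\fa$. Apply the boundedness of denominators to one $f_{\mathfrak t}$ for each narrow ideal class. This gives an integer $M\ge1$ such that $M\mathfrak c(\fa)$ is integral for all $\fa$.

\begin{definition}\label{def-ord}
Let $\fp\nmid\mathfrak n$ be a prime of $F$ of degree one whose residue characteristic $p$ is unramified in $L$. We call $\fp$ \textbf{$\tau$-ordinary} for $\mathbf f$ if $v_\wp(a(\fp))=m_\tau$ for some prime $\wp$ of $L$ above $\tau(\fp)$.
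\end{definition}

Equivalently, $\mathfrak c(\fp)$ is prime to $\wp$. The roots of the Hecke polynomial then have $\wp$-adic valuations $m_\tau$ and $m_\tau+k_\tau-1$, the Hodge slopes at $\tau$. Changing $L$ affects only finitely many primes.

\subsection{The height of the primitive}

For a place $v$ of $L$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, and put $n_v=[L_v:\Q_v]/[L:\Q]$. For a series $g=\sum b_\nu q^\nu$ over $L$ and $\omega>0$, put
\[
g_\omega=\sum_{\Tr\nu<\omega}b_\nu q^\nu,\qquad
|g_\omega|_v^+=\max\Bigl(1,\max_{\Tr\nu<\omega}|b_\nu|_v\Bigr),\qquad
\hgt(g_\omega)=\sum_vn_v\log|g_\omega|_v^+ .
\]

\begin{proposition}\label{prop-upper}
Write $Mf_{\cO_F}=\sum a_\nu q^\nu$ and $g=\sum a_\nu\tau(\nu)^{-1}q^\nu$. Let $\pi_\tau(x)$ count the $\tau$-ordinary primes of norm at most $x$. Then, for $x=\omega^d\to\infty$,
\[
\hgt(g_\omega)\le\tfrac1d\,\pi_\tau(x)\log x+O(\sqrt x\log x).
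\]
\end{proposition}

\begin{proof}
The $a_\nu$ are integral, and the exponents $\nu$ in $g_\omega$ are integers of norm at most $x$. By Hecke's bound the archimedean places contribute $O(\log x)$. For a prime $\fp$ of $F$, the places above $\tau(\fp)$ together contribute at most $\frac1d\log x$, because $\fp^e\mid\nu$ implies $\Nm\fp^e\le x$. So the primes of residue characteristic $p\le\sqrt x$ contribute $O(\sqrt x\log x)$.

Let $p>\sqrt x$. For large $x$, it is unramified in $L$ and prime to $M\mathfrak n$. If $\fp\mid\nu$, then $\fp$ has degree one, $p\le x$ and $\fp^2\nmid\nu$. Hence
\[
a_\nu\cO_L=\mathfrak c(\fp)\cdot M\mathfrak c(\nu\fp^{-1}).
\]
If $\fp$ is not $\tau$-ordinary, it follows that $v_\wp(a_\nu)\ge1=v_\wp(\tau(\nu))$ for every $\wp$ above $\tau(\fp)$. Such a prime contributes nothing.
\end{proof}

\section{Preparation}

\subsection{Notation}\label{sec-notation}

Throughout this section $d\ge3$. We write the embeddings of $F$ as $\nu\mapsto\nu_1,\dots,\nu_d$, the first being $\tau$. Put $\one=(1,\dots,1)$, $\epsilon=(1,0,\dots,0)$ and $\theta=(2\pi i)^{-1}\partial/\partial z_1$, so that $\theta q^\nu=\nu_1q^\nu$.

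We fix a nonzero cusp form $f=\sum a_\nu q^\nu$ of weight $k\in\Z^d$, not necessarily an eigenform, such that
\begin{equation}\label{eq-hyp}
\kappa:=k_1-2\ge0,\qquad a_\nu\in\cO_L,\qquad a_\nu=0\ \text{ unless }\ \nu\in1+2\cO_F .
\end{equation}
For $n\in\Z$ put $\theta^nf=\sum a_\nu\nu_1^nq^\nu$, and let $g=\theta^{-1}f$.

Let $E=F(\sqrt{-1})$, embedded in $\C$ over $\tau$. The theta series with harmonic coefficients
\[
\vartheta_j=\sum_{\alpha\in\cO_E}\alpha^jq^{\alpha\bar\alpha}\qquad(j\ge0)
\]
have weight $\one+j\epsilon$, on a congruence subgroup independent of $j$ \cite{Ei77}. Let $\mu$ be the number of roots of unity in $E$. If $\mu\mid j$, the coefficient of $q^1$ in $\vartheta_j$ is $\mu$, so $\vartheta_j\ne0$. Put
\[
h=\vartheta_0(2z),\qquad\eta=\theta h/h .
\]
The form $h$ has weight $\one$, constant term $1$, coefficients in $\Z$ and exponents in $2\cO_F$.

Enlarging $L$, we assume $E\subset L$, and we fix algebraically independent forms $\psi_0,\dots,\psi_d$ of a common parallel weight $w^\circ\one$, with coefficients in $\cO_L$. Fix a torsion-free congruence subgroup $\Gamma\subset SL_2(\cO_F)$ on which $f$, the $\psi_j$, and all $\vartheta_j(z)$ and $\vartheta_j(2z)$ are modular. The letters $c$ and $C$ denote positive constants that depend only on these data and may change from line to line.

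Let $M_w$ be the space of forms of weight $w\in\Z^d$ on $\Gamma$, and let $R=\bigoplus_wM_w$. We have $M_0=\C$, and $M_w=0$ for $w\ne0$ unless all $w_j\ge1$ \cite[Ch.~I, \S4]{Fr90}. The exponents of all these forms lie in one lattice $\Lambda\subset F$ and are zero or totally positive. For $u\ne0$ let $\ord u$ be the least trace of an exponent of $u$.

For $u\in M_w$ and $n\ge0$, the Rankin--Cohen bracket \cite{Coh75} in the first variable,
\begin{equation}\label{eq-RC}
[u,h]_n=\sum_{a\ge0}(-1)^a\binom{n+w_1-1}{a}\binom na\,\theta^{n-a}u\cdot\theta^ah ,
\end{equation}
lies in $M_{w+\one+2n\epsilon}$.

The series $f,\eta,\vartheta_0,\psi_0,\dots,\psi_d$ have coefficients in $\cO_L$. They and their conjugates converge absolutely when all $\operatorname{Im}z_j$ are large. Hence, if $\sum b_\nu q^\nu$ is a product of $n$ of them,
\begin{equation}\label{eq-growth}
|b_\nu|_v\le e^{C(n+\Tr\nu)}\qquad(v\mid\infty).
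\end{equation}

\subsection{Orders of vanishing and divisors}

We need a bound of Hecke--Sturm type that depends on the weights only through their product. The proof adapts the classical maximum principle argument. For explicit bounds over real quadratic fields see \cite{BP13}.

\begin{lemma}\label{lem-sturm}
If $0\ne u\in M_w$, then $\ord u\le C(w_1\cdots w_d)^{1/d}$. Consequently $\dim M_w\le Cw_1\cdots w_d$ when all $w_j\ge1$.
\end{lemma}

\begin{proof}
We may assume all $w_j\ge1$. Put $\bar w=(w_1\cdots w_d)^{1/d}$. By reduction theory there is a finite set $\Sigma\subset SL_2(F)$ such that each point of $\mathfrak H^d$ is $SL_2(\cO_F)$-equivalent to some $\gamma z$ with $\gamma\in\Sigma$ and $y_1\cdots y_d\ge c$, where $y=\operatorname{Im}z$. Let $U$ be the product of the forms $(fu)|\beta$, with $\beta$ running over the finite set $\Gamma\backslash\Gamma\Sigma^{-1}SL_2(\cO_F)$. It is a nonzero cusp form on $SL_2(\cO_F)$, of weight $w^*$ with $w_j^*\le Cw_j$. For each $\gamma\in\Sigma$ the form $U|\gamma$ has $u$ as a factor, so its exponents have trace at least $\ord u$.

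For some $\gamma\in\Sigma$, the function $|(U|\gamma)(z)|\prod y_j^{w_j^*/2}$ attains its maximum at a point $z$ with $y_1\cdots y_d\ge c$. It is invariant under $z\mapsto\varepsilon^2z$ for $\varepsilon$ in a fixed subgroup of finite index in $\cO_F^\times$. By the unit theorem we may therefore assume $y_j\ge2\lambda w_j$ for all $j$, where $\lambda=c/\bar w$.

Put $\varphi(\zeta)=(U|\gamma)(z+\zeta\one)$. On the line $\operatorname{Im}\zeta=-\lambda$, maximality gives
\[
|\varphi(\zeta)|\le|\varphi(0)|\prod_j\Bigl(1-\frac1{2w_j}\Bigr)^{-w_j^*/2}\le C|\varphi(0)| .
\]
The function $\varphi(\zeta)e^{-2\pi i\zeta\ord u}$ is a power series in $e^{2\pi i\zeta/m}$ for some integer $m\ge1$. The maximum principle gives $1\le Ce^{-2\pi\lambda\ord u}$, which is the first assertion. The second follows by counting the exponents of trace at most $C\bar w$.
\end{proof}

The next fact goes back to Freitag. It is the reason for assuming $d\ge3$.

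\begin{lemma}\label{lem-div}
Every effective algebraic divisor on $S=\Gamma\backslash\mathfrak H^d$ has a positive multiple that is the divisor of a form in some $M_w$.
\end{lemma}

\begin{proof}
As $d\ge3$, we have $H^1(S,\Q)=0$, and $H^2(S,\Q)$ is spanned by the Chern classes of the $d$ basic automorphic line bundles \cite[Ch.~III, \S6]{Fr90}. Let $\bar S$ be a smooth projective compactification. Then $H^1(\bar S,\Q)=0$, so $\Pic(\bar S)_\Q$ injects into $H^2(\bar S,\Q)$. The kernel of restriction to $H^2(S,\Q)$ is spanned by boundary divisors. Hence $\Pic(S)_\Q$ injects into $H^2(S,\Q)$ and is spanned by automorphic line bundles. By Koecher's principle their sections on $S$ are modular forms.
\end{proof}

\subsection{Hankel determinants of theta series}\label{sec-hankel}

For $\alpha\in\cO_E$ put $\|\alpha\|^2=\Tr_{F/\Q}(\alpha\bar\alpha)$. Let $\rho$ be a large real number, and let $N$ be the number of $\alpha\in\cO_E$ with $\|\alpha\|^2\le\rho$. Then
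\begin{equation}\label{eq-N}
c\rho^d\le N\le C\rho^d .
\end{equation}
Put $H=\det(\vartheta_{i+j})_{0\le i,j<N}$, a form of weight $(N^2,N,\dots,N)$. By the Cauchy--Binet formula,
\begin{equation}\label{eq-H}
H=\sum_{A\subset\cO_E,\ \#A=N}\ \prod_{\{\alpha,\beta\}\subset A}(\alpha-\beta)^2\ \prod_{\alpha\in A}q^{\alpha\bar\alpha},
\end{equation}
where the first product is over unordered pairs of distinct elements. The ball $\|\alpha\|^2\le\rho$ is the only set $A$ that minimises $\sum_A\|\alpha\|^2$. Therefore $H\ne0$ and
\begin{equation}\label{eq-ordH}
\ord H\ge cN^{1+1/d}.
\end{equation}

\begin{proposition}\label{prop-small}
For large $\rho$ there is a linearly independent set $\mathcal U\subset R$ of at least $cN^{2d+4}$ forms, with coefficients in $\cO_L$, having the following properties.
\begin{enumerate}
\item[(1)] Each $u\in\mathcal U$ has weight $(w_1,w',\dots,w')$ with $w_1\le CN^3$, where $w'\le CN^2$ is independent of $u$.
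\item[(2)] Let $K\ge2$ and $\Omega=K\rho N^2$. Let $\|u\|_v$ be the largest $v$-adic absolute value of a coefficient of $u$ with $\Tr\nu\le\Omega$. If $\rho$ is large in terms of $K$, then
\[
\sum_{v\nmid2}n_v\log\|u\|_v\le CN^3\log K\qquad(u\in\mathcal U),
\]
where the sum includes the archimedean places.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B=\lfloor c_0N^2\rfloor$, for a small constant $c_0$. Let $\mathcal U$ consist of the products
\[
u=H(z)^{N-a+b}\,H(2z)^a\,\vartheta_0^{N(N-b)}\,\vartheta_j\,\psi ,
\]
where $0\le a,b<N$, $0\le j<N(N-1)$, $\mu\mid j$, and $\psi$ is a monomial of degree $B$ in $\psi_0,\dots,\psi_d$. There are at least $cN^{2d+4}$ of them. Their weights are
\[
w'=2N^2+1+w^\circ B,\qquad w_1=w'+(N+b)N(N-1)+j,
\]
which gives (1).

The weight determines $(b,j)$. So a linear relation would give an equation $\sum_{a\le n}p_a\phi^a=0$ for $\phi=H(2z)/H(z)$, with $p_a\in M_{w^\circ B\one}$, $p_n\ne0$ and $n\ge1$. Then $p_n\phi$ is integral over the ring of holomorphic functions, hence holomorphic. By Lemma \ref{lem-div}, some form $\xi$, of weight $e=(e_1,\dots,e_d)$, has divisor $m$ times the polar divisor of $\phi$, with $m\ge1$. The forms $p_n^m/\xi$ and $H^m/\xi$ are holomorphic, so $e_1\le mw^\circ B$ and $e_l\le mN$ for $l\ge2$. The form $\xi\phi^m\in M_e$ has order at least $m\ord H$. Lemma \ref{lem-sturm} and \eqref{eq-ordH} now give
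\[
N^{d+1}\le CBN^{d-1}.
\]
This is false for small $c_0$, and linear independence follows.

For (2), let $n=N+b$ be the number of Hankel factors of $u$. Consider first the finite places. Let $\mathfrak P$ be a prime of $E$. By convexity, any $N$ elements of $\cO_E$ contain at least $N^2/(2\Nm\mathfrak P)-N/2$ pairs that are congruent modulo $\mathfrak P$. (This is the divisibility behind the generalised factorials of \cite{Bh97}.) Take all $\mathfrak P\nmid2$ with $\Nm\mathfrak P\le N$. By \eqref{eq-H}, the coefficients of $H$ lie in $\mathfrak v^2$ for an ideal $\mathfrak v\subset\cO_E$ prime to $2$ with
\[
\log\Nm\mathfrak v\ge\sum_{\mathfrak P}\Bigl(\frac{N^2}{2\Nm\mathfrak P}-\frac N2\Bigr)\log\Nm\mathfrak P\ge\frac{N^2}2\log N-CN^2 .
\]
The last step uses the estimates of Mertens and Chebyshev for $E$. Since $[E:\Q]=2d$, we obtain
\begin{equation}\label{eq-finite}
\sum_{v\nmid2\infty}n_v\log\|u\|_v\le-\frac{nN^2}{2d}\log N+CN^3 .
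\end{equation}

Now let $v\mid\infty$, and expand the $n$ Hankel factors by \eqref{eq-H}. Only tuples $(A_1,\dots,A_n)$ with $\sum_l\sum_{A_l}\|\alpha\|^2\le\Omega$ matter. Their number is at most
\[
e^\Omega\Bigl(\sum_\alpha e^{-\|\alpha\|^2}\Bigr)^{nN}\le e^{\Omega+CN^2}.
\]
For each set $A$ we have $\sum_{\{\alpha,\beta\}\subset A}|\alpha-\beta|_v^2\le N\sum_A\|\alpha\|^2$. So the term of a tuple is a product of $n\binom N2\ge N^3/4$ factors $(\alpha-\beta)^2$, whose absolute values have sum at most $K\rho N^3$. By the inequality of the means, its absolute value is at most $(4K\rho)^{nN^2/2}$.

The relevant coefficients of $\vartheta_j$ are at most $C\Omega^{d+j/2}$, and \eqref{eq-growth} applies to the other factors of $u$. For fixed $K$, both $\Omega$ and $N^2\log\Omega$ are $o(N^3)$. Hence
\[
\log\|u\|_v\le\frac{nN^2}2\log(4K\rho)+N^3 .
\]
By \eqref{eq-N} we have $\log\rho\le\frac1d\log N+C$. On adding \eqref{eq-finite}, the terms in $\log N$ cancel, and (2) follows.
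\end{proof}

\subsection{A zero estimate}\label{sec-zero}

Let $X$ and $Z$ be indeterminates of weights $k-2\epsilon$ and $2\epsilon$. They stand for $g$ and $\eta$. Define a derivation $\delta$ of weight $2\epsilon$ on $R[h^{-1}][X,Z]$ by
\begin{gather*}
\delta u=(\theta u-w_1\eta u)+w_1uZ\qquad(u\in M_w),\\
\delta Z=(\theta\eta-\eta^2)+Z^2,\qquad\delta X=f .
\end{gather*}
This is an algebraic form of the Maass--Shimura operator. The two parentheses equal $[u,h]_1/h$ and $[h,h]_2/(2h^2)$, so $h^2\delta$ preserves $R[X,Z]$.

Take further variables $Y$, $V$ and $t=(t_1,\dots,t_d)$. Define an injective homomorphism $\iota$, into formal series in $q^\nu,Y,V$ over $\C[t_1^{\pm1},\dots,t_d^{\pm1}]$, by
\[
\iota(u)=t^wu\quad(u\in M_w),\qquad\iota(X)=t^{k-2\epsilon}(g+Y),\qquad\iota(Z)=t_1^2(\eta+V).
\]
One checks on generators that $\iota\delta=\tilde\delta\iota$, where
\begin{equation}\label{eq-delta}
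\tilde\delta=t_1^2\Bigl(\theta+V\bigl(t_1\partial_{t_1}-V\partial_V-\kappa(g+Y)\partial_Y\bigr)\Bigr).
\end{equation}

Given $\omega>0$, assign to $q^\nu Y^bV^e$ the order $\Tr\nu+(b+e)\omega$. The order of a series is the least order of its monomials, and we put $\ord P=\ord\iota(P)$. This is a valuation. The order of $P$ is the least order of its homogeneous components, since $t$ separates them. By \eqref{eq-delta}, $\ord\delta P\ge\ord P$.

Let $\mathcal K$ be the fraction field of $R$. The grading gives an action of the torus $(\C^\times)^d$ on $\mathcal K(X,Z)$, and we call its eigenvectors homogeneous. The homogeneous elements of $\mathcal K$ are the quotients of modular forms. Monic irreducible factors of a homogeneous polynomial are homogeneous, because the torus has no proper subgroup of finite index.

\begin{lemma}\label{lem-stable}
Let $\pi$ be a monic homogeneous polynomial of degree $n\ge1$, either in $\mathcal K[Z]$ or in $\mathcal K(Z)[X]$. Then $\pi$ does not divide $\delta\pi$.
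\end{lemma}

\begin{proof}
Order $\Lambda$ by $\Tr\nu$ and then by $\nu_1$. Let $\mathcal F$ be the field of series $\sum b_\nu q^\nu$ with well-ordered support in $\Lambda$. On $\mathcal F$, each positive power of $\theta$ has kernel $\C$, and the image of $\theta$ contains no nonzero constant. We expand homogeneous elements of $\mathcal K[Z]$ in $\mathcal F[V]$ by applying $\iota$ and putting $t=\one$.

Suppose that $\pi\in\mathcal K[Z]$ divides $\delta\pi$. Its weight is $2n\epsilon$, so by \eqref{eq-delta} its expansion satisfies
\[
\theta\pi+2nV\pi-V^2\partial_V\pi=(nV+\gamma)\pi
\]
for some $\gamma\in\mathcal F$. Write $\pi=\phi_0V^a+\phi_1V^{a+1}+\cdots$ with $\phi_0\ne0$. The two lowest coefficients give $\theta\phi_0=\gamma\phi_0$ and $\theta(\phi_1/\phi_0)=a-n$. Thus $a=n$, and $\pi=(Z-\eta)^n$. This makes $\eta$ a meromorphic modular form of weight $2\epsilon$. Logarithmic differentiation of the transformation law of $h$ shows that it is not one.

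Suppose next that $\pi\in\mathcal K(Z)[X]$ divides $\delta\pi$. Then $\delta\pi=0$, for reasons of degree. The coefficient of $X^{n-1}$ yields $\xi\in\mathcal K(Z)$ of weight $k-2\epsilon$ with $\delta\xi=f$. By the first case, $\delta$ increases the order of any pole of $\xi$ in $Z$. So $\xi\in\mathcal K[Z]$.

Expand $\xi=\phi_0+\dots+\phi_jV^j$ with $\phi_j\ne0$. Then $\phi_j$ is also the leading coefficient in $Z$, hence a meromorphic modular form of first weight $\kappa-2j$. The equation $\delta\xi=f$ reads
\[
\theta\phi_0=f,\qquad\theta\phi_{i+1}=(i-\kappa)\phi_i\quad(0\le i\le j),
\]
with $\phi_{j+1}=0$. Therefore $j=\kappa$, and $\phi_j$ differs from $\pm\kappa!\,\theta^{-\kappa-1}f$ by a constant. The latter series converges on $\mathfrak H^d$. So $\phi_j$ is a nonconstant holomorphic modular form of first weight $-\kappa\le0$, which is impossible.
\end{proof}

We say that $P\in R[X,Z]$ has \emph{size at most $n$} if it is a sum of terms $uX^iZ^j$ with $u\in M_w$ and
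\[
i,\ j,\ w_1/N,\ w_2,\ \dots,\ w_d\le n .
\]
The next proof is an elimination by resultants in the manner of Brownawell and Masser \cite{BM80}.

\begin{proposition}\label{prop-zero}
Let $1\le J\le n$ be integers. If a nonzero $P\in R[X,Z]$ has size at most $n$ and $\ord P\ge J\omega$, then
\[
J^4\omega\le Cn^4N^{1/d}.
\]
\end{proposition}

\begin{proof}
We first construct a nonzero $P_1\in R[Z]$ of size at most $Cn^2$ and order at least $\frac12J(J+1)\omega$. Passing to a component, we may assume that $P$ is homogeneous.

Let $\pi$ be an irreducible factor of $P$ in $\mathcal K(Z)[X]$, of multiplicity $m\le n$. By Lemma \ref{lem-stable}, $\pi$ does not divide $(h^2\delta)^mP$. So a general $\C$-linear combination $Q_0$ of the $(h^2\delta)^mP$ with $0\le m\le n$ is nonzero and coprime to $P$. Put $Q=(X-\gamma)^JQ_0$, where $\gamma\in\C$ is not a root of $P$. Then $Q$ is coprime to $P$. It has size at most $Cn$, order at least $J\omega$, and degree at least $J$ in $X$.

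The resultant $P_1=\operatorname{Res}_X(P,Q)$ is nonzero and has size at most $Cn^2$. Up to a monomial in $t$, we have $\iota(P_1)=\operatorname{Res}_Y(\iota P,\iota Q)$. The rows of this Sylvester matrix list the coefficients of the polynomials $Y^a\iota(P)$ and $Y^a\iota(Q)$. There are at least $J$ columns, and the entries in the column of $Y^b$ have order at least $\max(0,J-b)\,\omega$. Hence $\ord P_1\ge\frac12J(J+1)\omega$.

Repeat the construction for $P_1$, with $Z$ and $V$ in place of $X$ and $Y$. It gives a nonzero element of $R$ of size at most $Cn^4$ and order at least $J^4\omega/8$. Apply Lemma \ref{lem-sturm} to a nonzero homogeneous component.
\end{proof}

\subsection{A $2$-adic expansion of the primitive}\label{sec-2adic}

From now on we specialise $\iota$ by putting $t_2=\dots=t_d=1$ and $t_1=1+T$. Let $\cO$ be the ring of elements of $L$ that are integral at all places above $2$. Let $I$ be the ideal $(2,T)$ in the ring of formal series in $T,Y,V,q^\nu$ over $\cO$. Thus in an element of $I^s$, the coefficient of $T^aY^bV^eq^\nu$ is divisible by $2^{s-a}$ for $a\le s$. For $s\le0$ we take $I^s$ to be the whole ring.

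The following is an elementary substitute for Coleman's theorem that the Eichler integral of a depleted form is overconvergent \cite{Col96}; compare \cite[Prop.~4.1]{WYZ26}. What matters is that the degree in $Z$ and the last $d-1$ weights do not grow with $i$.

\begin{proposition}\label{prop-2adic}
There are a series $\tilde g$ in $q^\nu$ and $V$ over $\cO$, with $\tilde g\equiv g\pmod V$, and elements $G_i\in h^{-2k_1}R[Z]$ for $i\ge0$, such that:
\begin{enumerate}
\item[(1)] $G_i$ has degree at most $\kappa$ in $Z$, and its homogeneous components have weights $(w_1,k_2,\dots,k_d)$ with $w_1\le2i+3k_1$;
\item[(2)] $\iota(G_i)\in I^{\lceil i/2\rceil-\kappa}$, and $\sum_i\iota(G_i)=t_1^\kappa\tilde g$ in the $I$-adic topology.
\end{enumerate}
\end{proposition}

\begin{proof}
Formula \eqref{eq-RC} defines $[f,h]_n$ as a finite sum of series over $\cO$ for every integer $n\ge1-k_1$. At $n=1-k_1$ only the term $a=0$ survives, so
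\[
[f,h]_{1-k_1}=h\Phi,\qquad\text{where }\Phi=\theta^{-\kappa-1}f .
\]
We recover this value from the modular forms $[f,h]_n$, $n\ge0$, by Newton interpolation. Put $\beta_n=t_1^{2n}[f,h]_n$, and let $\nabla$ be the forward difference operator in $n$.

Write $h=\sum h_\lambda q^\lambda$. Each coefficient of $\beta_n$ is an $\cO$-linear combination, with weights independent of $n$, of terms
\[
\lambda_1^a\,p_a(n)\,(t_1^2\nu_1)^n,\qquad p_a(n)=\binom{n+k_1-1}a\binom na .
\]
Here $\lambda_1\in2\cO$, and $t_1^2\nu_1-1\in I$ by \eqref{eq-hyp}. The polynomial $p_a$ is integer-valued of degree $2a$. By the Leibniz rule for differences, $\nabla^i$ takes such a term into $I^{a+\max(0,\,i-2a)}$. Therefore
\begin{equation}\label{eq-diff}
(\nabla^i\beta)_n\in I^{\lceil i/2\rceil}\qquad(n\ge1-k_1).
\end{equation}
In $\Z[\nabla]$ we have $(1+\nabla)^{k_1-1}\sum_{i<m}\binom{1-k_1}i\nabla^i\equiv1\pmod{\nabla^m}$. Apply this at $n=1-k_1$ and use \eqref{eq-diff}. We get
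\[
\beta_{1-k_1}=\sum_{i\ge0}\binom{1-k_1}i(\nabla^i\beta)_0 .
\]

Now put
\[
\Phi_i=\binom{1-k_1}i\sum_{n=0}^i(-1)^{i-n}\binom in\frac{[f,h]_n}h\in h^{-1}R,\qquad G_i=\delta^\kappa\Phi_i .
\]
Then (1) holds, and $h^{2k_1}G_i\in R[Z]$ since each application of $\delta$ introduces at most $h^2$ into the denominator. We have shown that $\iota(\Phi_i)\in I^{\lceil i/2\rceil}$ and $\sum_i\iota(\Phi_i)=t_1^{-\kappa}\Phi$. By \eqref{eq-delta}, $\tilde\delta$ maps $I^s$ into $I^{s-1}$, and $\tilde\delta^\kappa(t_1^{-\kappa}\Phi)=t_1^\kappa\tilde g$ with $\tilde g\equiv\theta^\kappa\Phi=g\pmod V$. This proves (2).
\end{proof}

\section{Main Theorems}

\subsection{The lower bound for the height}

\begin{theorem}\label{thm-height}
Let $d\ge3$. Let $f=\sum a_\nu q^\nu$ be a nonzero Hilbert cusp form on a congruence subgroup, with $k_1\ge2$ and coefficients in $\cO_L$. Put $g=\sum a_\nu\nu_1^{-1}q^\nu$. Then there is $c>0$ such that $\hgt(g_\omega)\ge c\,\omega^d$ for all large $\omega$.
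\end{theorem}

The order $\omega^d$ is optimal, by the proof of Proposition \ref{prop-upper}.

\begin{proof}
Choose $\nu_0$ with $a_{\nu_0}\ne0$. The series $\sum_{\nu\in1+2\cO_F}a_{\nu_0\nu}q^\nu$ is a linear combination of translates of $f(z/\nu_0)$ by elements of $F$. It is thus a nonzero cusp form of weight $k$ on a congruence subgroup. Its primitive, truncated at $\omega$, has height at most $\hgt(g_{C\omega})+C$. So we may assume \eqref{eq-hyp} and use Section 3.

\medskip
\noindent\emph{Step 1: a nonzero determinant.} Let $K$ be a large number, to be fixed at the end. Until then no constant depends on $K$. Let $\rho$ be large in terms of $K$, let $N$ and $\mathcal U$ be as in \S\ref{sec-hankel}, and put
\[
\omega=K\rho,\qquad D=N^2 .
\]
Consider the homogeneous polynomials
\begin{equation}\label{eq-rows}
P=u\,f^{D-i}X^iZ^j\qquad(u\in\mathcal U,\ \ 0\le i,j<D).
\end{equation}
They are linearly independent, and their number $r$ satisfies $cN^{2d+8}\le r\le CN^{2d+8}$. They have size at most $CN^2$ and the same last $d-1$ weights. Their first weights lie in $[0,W]$ for an integer $W\le CN^3$.

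Put $J=\lceil C_1K^{-1/4}N^2\rceil$ for a large constant $C_1$. For large $K$ and $\rho$ we have
\begin{equation}\label{eq-J}
J\le2C_1K^{-1/4}N^2\le N^2,
\end{equation}
and in particular $J\omega\le\Omega$. By Proposition \ref{prop-zero} and \eqref{eq-N}, we can choose $C_1$ so that every nonzero linear combination of the polynomials \eqref{eq-rows} has order less than $J\omega$.

Let $\iota_\omega$ be defined like $\iota$, with $g_\omega$ in place of $g$. Explicitly,
\begin{equation}\label{eq-entry}
\iota_\omega(P)=(1+T)^{w_1(P)}\,u\,f^{D-i}\,(g_\omega+Y)^i\,(\eta+V)^j .
\end{equation}
The two maps differ by the substitution $Y\mapsto Y-(g-g_\omega)$. It preserves orders, because $\ord(g-g_\omega)\ge\omega$.

Let $\mathbf M$ be the matrix with one row for each $P$ in \eqref{eq-rows}. That row lists the coefficients in $\iota_\omega(P)$ of the monomials $T^aY^bV^eq^\nu$ with $a\le W$ and $\Tr\nu+(b+e)\omega<J\omega$. No information is lost by specialising $t_2,\dots,t_d$, since these occur to the same powers in every row. Thus $\mathbf M$ has rank $r$. Fix a nonzero $r\times r$ minor $\mathcal D\in L$.

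\medskip
\noindent\emph{Step 2: the places not above $2$.} At a finite place $v$, the entries of the row \eqref{eq-entry} are at most $\|u\|_v(|g_\omega|_v^+)^D$ in absolute value. At an archimedean place, \eqref{eq-growth} gives the same bound with the extra factor
\[
2^W\,e^{C(D+\Omega)}\,(C\omega^d)^D\le e^{CN^3},
\]
and expanding the determinant adds a factor $r!$. By Proposition \ref{prop-small}(2),
\begin{equation}\label{eq-odd}
\sum_{v\nmid2}n_v\log|\mathcal D|_v\le r\bigl(CN^3\log K+N^2\hgt(g_\omega)\bigr).
\end{equation}

\medskip
\noindent\emph{Step 3: the places above $2$.} The entries of $\mathbf M$ lie in $\cO$. Put $s=\lfloor c_1K^{1/8}N^3\rfloor$ for a small constant $c_1$. For large $K$ we have $s>W$. We show that $\mathbf M$ is congruent modulo $2^{s-W}$ to a matrix over $\cO$ of rank at most $r/2$.

With the notation of Proposition \ref{prop-2adic}, put $\tilde Y=t_1^\kappa(Y+g_\omega-\tilde g)$. This series has coefficients in $\cO$ and order at least $\omega$, and $\iota_\omega(X)=\tilde Y+t_1^\kappa\tilde g$. For $0\le m<D$ put
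\[
G^{[m]}=\sum_{i_1+\dots+i_m\le2(s+\kappa D)}G_{i_1}\cdots G_{i_m},
\]
with $G^{[0]}=1$. By Proposition \ref{prop-2adic}(2), $\iota(G^{[m]})\equiv(t_1^\kappa\tilde g)^m\pmod{I^s}$. Hence, modulo $I^s$ and terms of order at least $J\omega$,
\begin{equation}\label{eq-approx}
\iota_\omega(P)\equiv\sum_{b<J,\ b\le i}\binom ib\,\tilde Y^b\ \iota\bigl(u\,f^{D-i}Z^jG^{[i-b]}\bigr).
\end{equation}
Form $\mathbf M'$ from the right sides of \eqref{eq-approx}, as $\mathbf M$ was formed from the left sides. Then $\mathbf M\equiv\mathbf M'\pmod{2^{s-W}}$.

Fix $b$ and let $P$ vary. The elements
\[
h^{2k_1D}\,u\,f^{D-i}Z^jG^{[i-b]}
\]
lie in $R[Z]$ and have degree at most $CN^2$ in $Z$. The last $d-1$ weights of their coefficients depend only on $b$ and are at most $CN^2$. The first weights are at most $C(N^3+s)$. Summing the dimension bound of Lemma \ref{lem-sturm} over the first weight, we see that these elements span a space of dimension at most
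\[
CN^2\cdot(N^3+s)^2\cdot N^{2d-2}.
\]
There are $J$ values of $b$. By \eqref{eq-J}, therefore,
\[
\operatorname{rank}\mathbf M'\le CK^{-1/4}(1+c_1K^{1/8})^2N^{2d+8}.
\]
This is at most $r/2$ if $c_1$ is small and $K$ is large.

Write $\mathbf M=\mathbf M'+2^{s-W}\mathbf M''$ with $\mathbf M''$ over $\cO$, and expand $\mathcal D$ by multilinearity in the rows. A term with more than $r/2$ rows from $\mathbf M'$ vanishes. Hence
\begin{equation}\label{eq-two}
\sum_{v\mid2}n_v\log|\mathcal D|_v\le-\frac r2(s-W)\log2 .
\end{equation}

\medskip
\noindent\emph{Step 4: conclusion.} By the product formula, the left sides of \eqref{eq-odd} and \eqref{eq-two} have sum zero. It follows that
\[
N^2\hgt(g_\omega)\ge\bigl(cK^{1/8}-C\log K\bigr)N^3 .
\]
Fix $K$ so large that the preceding requirements hold and the parenthesis exceeds $1$. By \eqref{eq-N}, $\hgt(g_\omega)\ge N\ge c(\omega/K)^d$. As $\rho$ was any large real number, this holds for all large $\omega$.
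\end{proof}

\subsection{Ordinary primes}

We return to a totally real field $F$ of any degree $d\ge1$.

\begin{theorem}\label{thm-main}
Let $\mathbf f$ be a cuspidal Hilbert newform over $F$ whose weights $k_\sigma\ge1$ have the same parity, and suppose $k_\tau\ge2$. Then the set of $\tau$-ordinary primes of $\mathbf f$ is abundant.
\end{theorem}

\begin{proof}
Suppose first that $d\ge3$. The form $Mf_{\cO_F}$ has integral coefficients, and it is nonzero because $a(\cO_F)=1$. Theorem \ref{thm-height} and Proposition \ref{prop-upper} give
\[
cx\le\tfrac1d\,\pi_\tau(x)\log x+O(\sqrt x\log x)
\]
for all large $x$. So $\pi_\tau(x)\gg x/\log x$, as required.

If $d\le2$, choose a totally real cyclic cubic extension $F'/F$ and an embedding $\tau'$ of $F'$ above $\tau$. By Langlands \cite{La80}, $\mathbf f$ has a cuspidal base change $\mathbf f'$ to $F'$. Its weight at an embedding is that of $\mathbf f$ at the restriction, and $a'(\fp')=a(\fp)$ for almost all primes $\fp'\mid\fp$ of degree one. Thus almost every $\tau'$-ordinary prime of $\mathbf f'$ lies above a $\tau$-ordinary prime of $\mathbf f$ of the same norm. At most three primes lie above each $\fp$, so the result follows from the first case.
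\end{proof}

\section{Applications and examples}

\subsection{Splitting conditions}

We use the rank two case of the potential automorphy theorem \cite[Th.~5.4.1]{BLGGT14}. Consider a weakly compatible system of two-dimensional representations of the Galois group of a totally real field. Suppose that it is irreducible and totally odd, and has distinct Hodge--Tate weights at every embedding. Then over some finite totally real extension it is attached, up to a Tate twist, to a cuspidal Hilbert newform with all weights at least $2$.

Irreducibility is automatic when the system is pure, say of weight $i$. Indeed, a Hodge--Tate character of a totally real field is a power of the cyclotomic character times a character of finite order. A one-dimensional constituent would therefore have Hodge--Tate weight $i/2$. So would the other constituent, contrary to the hypothesis on the weights.

\begin{corollary}\label{cor-split}
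Let $\mathbf f$ be as in Theorem \ref{thm-main}, with all $k_\sigma\ge2$, and let $F_1$ be a totally real number field. For every $\tau$, the $\tau$-ordinary primes whose residue characteristic splits completely in $F_1$ are abundant.
\end{corollary}

\begin{proof}
We may assume that $F_1$ contains $F$ and is Galois over $\Q$. The Galois representations of $\mathbf f$ form a pure, totally odd, weakly compatible system with distinct Hodge--Tate weights \cite{Bl06,Sk09}. Apply potential automorphy to its restriction to $F_1$. We obtain a base change of $\mathbf f$ to a totally real field $F'\supset F_1$. Now apply Theorem \ref{thm-main} over $F'$ and descend as in its proof. An unramified prime of $F'$ of degree one lies above a rational prime that splits completely in $F_1$.
\end{proof}

For example, let $\sum a(n)q^n$ be an elliptic newform with rational coefficients, of any level and any weight $k\ge2$, and let $m\ge1$. Take $F_1=\Q(\cos(2\pi/m))$. Then a positive proportion of primes satisfy
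\[
p\equiv\pm1\pmod m\qquad\text{and}\qquad p\nmid a(p).
\]

\subsection{Motives of rank two}

\begin{corollary}\label{cor-rank2}
Let $X$ be a smooth projective variety over a totally real field $F$, with $b_i(X)=2$. Then the primes of $F$ that are ordinary for $X$ in degree $i$ are abundant.
\end{corollary}

\begin{proof}
The Hodge types are $(a,b)$ and $(b,a)$ with $a\le b$. If $a=b$, the Hodge polygon is a segment, and almost all primes are ordinary by Mazur's theorem.

Let $a<b$. The groups $H^i(X_{\bar F},\Q_\ell)(a)$ form a pure weakly compatible system with rational Frobenius polynomials and Hodge--Tate weights $0$ and $b-a$. It is totally odd, because each complex conjugation exchanges $H^{a,b}$ and $H^{b,a}$. Over some totally real $F'/F$ it is therefore attached to a newform of parallel weight $b-a+1$ with rational eigenvalues.

By Theorem \ref{thm-main}, the trace of Frobenius is prime to $p$ at an abundant set of primes of $F'$ of degree one. The same then holds for $F$. At these primes the Frobenius slopes on $H^i(X)$ are $a$ and $b$. They agree with the crystalline slopes by Katz and Messing \cite{KM74}.
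\end{proof}

In particular, a rigid Calabi--Yau threefold over a totally real field has $b_3=2$, so its reduction is ordinary in degree $3$ at a positive proportion of primes.

\begin{thebibliography}{BLGGT14}

\bibitem[BLGGT14]{BLGGT14} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor. Potential automorphy and change of weight. \emph{Ann. of Math. (2)}, 179:501--609, 2014.

\bibitem[Bh97]{Bh97} M. Bhargava. $P$-orderings and polynomial functions on arbitrary subsets of Dedekind rings. \emph{J. Reine Angew. Math.}, 490:101--127, 1997.

\bibitem[Bl06]{Bl06} D. Blasius. Hilbert modular forms and the Ramanujan conjecture. In \emph{Noncommutative geometry and number theory}, 35--56. Vieweg, 2006.

\bibitem[BM80]{BM80} W. D. Brownawell and D. W. Masser. Multiplicity estimates for analytic functions I. \emph{J. Reine Angew. Math.}, 314:200--216, 1980.

\bibitem[BP13]{BP13} J. I. Burgos Gil and A. Pacetti. Hecke and Sturm bounds for Hilbert modular forms over real quadratic fields. arXiv:1310.6991.

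\bibitem[CDT24]{CDT24} F. Calegari, V. Dimitrov and Y. Tang. The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$. arXiv:2408.15403.

\bibitem[Coh75]{Coh75} H. Cohen. Sums involving the values at negative integers of $L$-functions of quadratic characters. \emph{Math. Ann.}, 217:271--285, 1975.

\bibitem[Col96]{Col96} R. Coleman. Classical and overconvergent modular forms. \emph{Invent. Math.}, 124:215--241, 1996.

\bibitem[Ei77]{Ei77} M. Eichler. On theta functions of real algebraic number fields. \emph{Acta Arith.}, 33:269--292, 1977.

\bibitem[Fi20]{Fi20} F. Fit\'e. Ordinary primes for some varieties with extra endomorphisms. arXiv:2005.10185.

\bibitem[Fr90]{Fr90} E. Freitag. \emph{Hilbert modular forms}. Springer, 1990.

\bibitem[Ge09]{Ge09} T. Gee. The Sato--Tate conjecture for modular forms of weight 3. \emph{Doc. Math.}, 14:771--800, 2009.

\bibitem[KM74]{KM74} N. M. Katz and W. Messing. Some consequences of the Riemann hypothesis for varieties over finite fields. \emph{Invent. Math.}, 23:73--77, 1974.

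\bibitem[La80]{La80} R. P. Langlands. \emph{Base change for $GL(2)$}. Ann. of Math. Studies 96. Princeton Univ. Press, 1980.

\bibitem[Lau94]{Lau94} M. Laurent. Linear forms in two logarithms and interpolation determinants. \emph{Acta Arith.}, 66:181--199, 1994.

\bibitem[Ma73]{Ma73} B. Mazur. Frobenius and the Hodge filtration (estimates). \emph{Ann. of Math. (2)}, 98:58--95, 1973.

\bibitem[Og82]{Og82} A. Ogus. Hodge cycles and crystalline cohomology. In \emph{Hodge cycles, motives and Shimura varieties}, LNM 900, 357--414. Springer, 1982.

\bibitem[Pi98]{Pi98} R. Pink. $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture. \emph{J. Reine Angew. Math.}, 495:187--237, 1998.

\bibitem[Ra78]{Ra78} M. Rapoport. Compactifications de l'espace de modules de Hilbert--Blumenthal. \emph{Compositio Math.}, 36:255--335, 1978.

\bibitem[Sa16]{Sa16} W. Sawin. Ordinary primes for Abelian surfaces. \emph{C. R. Math.}, 354:566--568, 2016.

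\bibitem[Sh78]{Sh78} G. Shimura. The special values of the zeta functions associated with Hilbert modular forms. \emph{Duke Math. J.}, 45:637--679, 1978.

\bibitem[Sk09]{Sk09} C. Skinner. A note on the $p$-adic Galois representations attached to Hilbert modular forms. \emph{Doc. Math.}, 14:241--258, 2009.

\bibitem[Su20]{Su20} J. Suh. Ordinary primes in Hilbert modular varieties. \emph{Compos. Math.}, 156:647--678, 2020.

\bibitem[WYZ26]{WYZ26} H. Wang, S. Yi and B. Zhang. A positive proportion of primes are ordinary for Ramanujan's discriminant. arXiv:2612.16169.

\bibitem[WZ25]{WZ25} T. Wang and P. Zhang. Ordinary primes for $\mathrm{GL}_2$-type abelian varieties and weight 2 modular forms. arXiv:2503.21111.

\end{thebibliography}

\end{document}
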